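\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\perc}{\mathrm{perc}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}

\title{Quantum percolation on graphs of large girth\\ below the logarithmic scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bond percolation with any parameter $p<1$ on an arbitrary graph of bounded degree and girth $g$. Moment methods describe its spectrum down to the scale $1/g$. We prove that, at every energy and down to the scale $e^{-c(1-p)g}$, each diagonal entry of the resolvent has nearly the same law as for percolation on the universal cover. For regular graphs, it follows that the empirical measure of the eigenvalues converges exponentially fast in the girth. Moreover, whenever the percolated tree has absolutely continuous spectrum, the corresponding proportion of the eigenvectors, up to an arbitrarily small error, have all their entries exponentially small in the girth. On deterministic graphs of logarithmic girth, such as the Ramanujan graphs of Lubotzky, Phillips and Sarnak, these bounds are polynomial in the number of vertices. This answers two questions of Bordenave for tree-like graphs and all $p<1$. No expansion is assumed. The main tool is a coupling inspired by the adversary method of quantum query complexity.
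\end{abstract}

\section{Introduction}

Quantum percolation, introduced by de Gennes, Lafore and Millot \cite{GLM}, is the spectral theory of the adjacency operator of a randomly diluted graph. On the infinite regular tree, a good deal is now known. Absolutely continuous spectrum exists when few edges are removed, by Bordenave \cite{B}, and more generally when the mean degree is large enough, by Arras and Bordenave \cite{AB}. It is absent just above the classical threshold, by Becker and Oltman \cite{BO}. The density of states has a continuous part, and even an absolutely continuous part, in the whole supercritical phase, by Bordenave, Sen and Vir\'ag \cite{BSV} and Bordiga, Cipolloni and Salvi \cite{BCS}.

It is much less clear what these results say about a finite graph $G$ on $n$ vertices whose balls of radius $h$ are trees. The spectral measures of the finite and infinite models have the same first $2h$ moments. This determines them at the scale $1/h$, which is at best of order $1/\log n$. Essentially this scale appears in the local laws of \cite{DP,Gei,B}, and it leads to the bounds of order $h^{-1/2}$ on the entries of eigenvectors which follow from Brooks and Lindenstrauss \cite{BL} and Le Masson and Sabri \cite{LS}. The last two papers also bound the mass of eigenvectors on small sets; see \cite{GS} for nearly extremal examples, and \cite{ALM,AS} for quantum ergodicity. Polynomial scales have been reached when the base graph is itself random: see \cite{BHY,HY} for random regular graphs, \cite{HX} for random lifts and \cite{OAI} for weak Anderson disorder on random regular graphs. These results do not apply to a given graph, for instance a Cayley graph.

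Two questions are raised in \cite{B}, after Corollary 6 and Theorem 9 there. Does the local law for percolation hold at some scale $o(1/h)$ inside the spectrum? Can the size of the entries in the delocalization statement be reduced to $o(h^{-1/2})$? In this paper we show that, for graphs which are locally close to a regular tree and for every $p<1$, both quantities can be taken exponentially small in $h$. The only randomness that we use is that of the percolation. The case $p=1$, and local limits other than trees, are not covered by our method.

The rest of this introduction gives the definitions and the statements. Section \ref{sec:coupling} proves the basic resolvent bound. Section \ref{sec:cover} compares a graph with its universal cover, and Section \ref{sec:rate} deduces rates of convergence. Section \ref{sec:tree} contains an estimate on the infinite tree, which is applied to eigenvectors in Section \ref{sec:deloc}.

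\subsection{Adjacency operator and spectral measures}

Throughout, $d\geq 3$ and $h\geq 2$ are integers and $0<p<1$. Graphs are simple, finite or countable, and have degrees at most $d$. Unless stated otherwise, $C$ is a constant which depends only on $d$ and may change from line to line. The subgraph induced by the vertices within distance $r$ of a vertex $o$ is denoted by $(G,o)_r$.

In $\perc(G,p)$, each edge $f$ of $G$ is open ($\omega_f=1$) with probability $p$ and closed ($\omega_f=0$) otherwise, independently of the other edges. The adjacency operator and its resolvent are
$$
(A\psi)(x)=\sum_{y\sim x}\omega_{xy}\psi(y),\qquad R=R^G(z)=(A-z)^{-1},\qquad z=\lambda+i\eta,\quad \eta>0 .
$$
We write $R_{xy}=\langle e_x,Re_y\rangle$, where $(e_x)$ is the canonical basis and the inner product is linear in its second argument. Then $R_{xy}=R_{yx}$, $\|R\|\leq 1/\eta$, and
\begin{equation}\label{eq:ward}
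\Im\langle\phi,R\phi\rangle=\eta\|R\phi\|^2 .
\end{equation}
The Cauchy-Stieltjes transform of a measure $\nu$ is $g_\nu(z)=\int (t-z)^{-1}d\nu(t)$. The spectral measure $\mu^{e_x}_{\perc(G,p)}$ is the probability measure whose transform is $R_{xx}$. If $H$ is a finite graph, $\mu_H$ is the empirical measure of its eigenvalues.

Let $\dT_d$ be the infinite $d$-regular tree, with root $o$. The density of states and the mean absolutely continuous mass of the percolated tree are
$$
\mu=\dE\,\mu^{e_o}_{\perc(\dT_d,p)}\qquad\hbox{and}\qquad m(p)=\dE\,\big(\mu^{e_o}_{\perc(\dT_d,p)}\big)_{ac}(\dR).
$$
Finally, $W$ is the $L^1$-Wasserstein distance between laws on $\dC$. For random variables, we write
$$
W(X,Y)=\sup_{\varphi}\big|\dE\varphi(X)-\dE\varphi(Y)\big|,
$$
where $\varphi$ runs over real $1$-Lipschitz functions. This is also the minimum of $\dE|X-Y|$ over all couplings.

\subsection{Local law at an exponentially small scale}

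The universal cover of $G$ at $o$ is the tree $T$ of non-backtracking paths starting from $o$. Its root is again called $o$. In $\perc(T,p)$ all edges are independent, including those which lie over the same edge of $G$.

\begin{theorem}\label{th:cover}
Let $G$ have girth at least $2h+2$ and let $T$ be its universal cover at $o$. For all $z=\lambda+i\eta$ with $\lambda\in\dR$ and $0<\eta\leq 1$,
$$
W\big(R^G_{oo}(z),R^T_{oo}(z)\big)\leq C\,\eta^{-16}\,e^{-(1-p)h/32}.
$$
\end{theorem}

There is no condition on the energy or on the spectral type of the tree. In particular, the bound holds near the dense set of atoms which is typical of quantum percolation \cite{CCFST}.

For finite graphs we allow some short cycles, as in \cite{B}. Let $G$ have $n$ vertices, and let $B(h)$ be the number of vertices $x$ such that $(G,x)_h$ and $(\dT_d,o)_h$ are not isomorphic as rooted graphs. We set
\begin{equation}\label{eq:delta}
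\delta=e^{-(1-p)h}+\frac{B(h)}{n}.
\end{equation}
If $G$ is $d$-regular with girth at least $a\log n$, as are the graphs of \cite{LPS}, then $h$ can be chosen so that $\delta=O(n^{-a(1-p)/2})$.

\begin{theorem}\label{th:rate}
With probability at least $1-\exp(-\sqrt n/d)$,
$$
W\big(\mu_{\perc(G,p)},\mu\big)\leq C\,\delta^{1/600}.
$$
\end{theorem}

\begin{corollary}\label{cor:rate}
Assume that $\delta<1$ and set $s=\delta^{1/1200}$. On the event of Theorem \ref{th:rate}, the following holds.
\begin{enumerate}[(i)]
\item For all $z$ with $\eta=\Im z>0$, we have $|g_{\mu_{\perc(G,p)}}(z)-g_\mu(z)|\leq C(s/\eta)^2$.
\item For all $a\leq b$,
$$
\mu([a+s,b-s])-Cs\leq\mu_{\perc(G,p)}([a,b])\leq\mu([a-s,b+s])+Cs.
$$
\item For every interval $I$, possibly reduced to a point, $|\mu_{\perc(G,p)}(I)-\mu(I)|\leq C/\sqrt{\log(1/\delta)}$.
\end{enumerate}
\end{corollary}

For comparison, \cite[Corollary 6]{B} requires $\eta\geq 20d\log(2h)/h$. By (ii) and Lebesgue's differentiation theorem, for almost every $\lambda$ the number of eigenvalues in $[\lambda-t,\lambda+t]$ is $2tn(\bar f(\lambda)+o(1))$ whenever $s\ll t\ll1$. Here $\bar f$ is the density of the absolutely continuous part of $\mu$. By \cite{BCS}, it is positive almost everywhere on $[-2\sqrt{d-1},2\sqrt{d-1}]$ as soon as $p(d-1)>1$.

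We have not optimized the exponents, but the convergence cannot be faster than exponential. Indeed, let $G$ be $d$-regular and vertex-transitive with girth $g$. Counting closed walks shows that the moment of order $g$ of $\dE\mu_{\perc(G,p)}$ exceeds that of $\mu$ by at least $2p^g$. Hence $W(\dE\mu_{\perc(G,p)},\mu)\geq (p/d)^g/g$. Note also that $C$ does not depend on $p$. When $B(h)=0$, removing a proportion $K(\log h)/h$ of the edges, with $K$ a large constant, is thus enough to go below the scale $1/h$.

\subsection{Delocalization of eigenvectors}

A positive proportion of the vertices of $\perc(G,p)$ lie in small clusters, so not all eigenvectors can be delocalized. The next theorem shows that the absolutely continuous spectrum of the tree gives rise to the expected number of delocalized ones.

\begin{theorem}\label{th:deloc}
For every $\veps>0$ there exists $c=c(d,p,\veps)>0$ with the following property. Let $G$ have $n$ vertices and assume that $\delta\leq c$. Then, with probability at least $1-2\exp(-c\sqrt n)$, every orthonormal basis of eigenvectors of $\perc(G,p)$ contains at least $(m(p)-\veps)n$ vectors $\psi$ such that
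$$
\|\psi\|_\infty\leq\delta^{c}.
$$
\end{theorem}

By \cite[Theorem 3]{B}, $m(p)\to1$ as $p\to1$. Hence, for $p<1$ close enough to $1$, ninety-nine percent of the eigenvectors of percolation on any large $d$-regular graph of logarithmic girth satisfy $\|\psi\|_\infty\leq n^{-c'}$ with high probability, for some $c'>0$. In \cite[Theorem 9]{B}, the conclusion is that a fixed part of the mass of $\psi$ is carried by entries of size $O(\sqrt{\log h/h})$.

\subsection{Decay of the resolvent}

All these results rest on the following inequality. We set
$$
\theta=\frac{3+p}{4}\leq e^{-(1-p)/4}.
$$

\begin{theorem}\label{th:decay}
Let $0\leq k<r$ be integers and assume that $(G,o)_r$ is a tree. Write $|x|$ for the distance from $o$ to $x$, and let $\phi$ be a deterministic unit vector such that $\phi(x)=0$ for $|x|<r$. Fix arbitrarily the states of the edges outside $(G,o)_r$, and average over the other edges. Then, for all $z$ with $\eta=\Im z>0$,
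$$
\dE\sum_{|x|\leq k}|(R\phi)(x)|^2\leq\sqrt d\;\theta^{\,r-k}\,\eta^{-3}.
$$
\end{theorem}

The Combes-Thomas estimate gives a decay rate of order $\eta$, and for $p=1$ nothing better is true inside the spectrum. Here the rate does not depend on $\eta$, even in the delocalized phase. The reason is that the cluster of $o$ meets the sphere of radius $r$ in an exponentially sparse random set, which a wave coming from outside has to find. The wave may enter and leave the ball many times before it is damped, so it behaves like a quantum search algorithm with about $1/\eta$ queries. Our proof transposes to resolvents the adversary method of Ambainis \cite{Amb}, in its spectral form \cite{BSS}. The recursive structure of the coupling is suggested by the composition of adversary bounds \cite{HLS}. No result from these papers is needed.

\section{A coupling bound on the resolvent}\label{sec:coupling}

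In this section we prove Theorem \ref{th:decay}. For $1\leq|y|\leq r$, let $y^-$ be the parent of $y$ and let $\omega_y$ be the state of the edge $y^-y$. We may also fix the states of the edges of $(G,o)_k$. Only the variables $\omega_y$ with $k<|y|\leq r$ remain random.

\subsection{Resampling a cluster}

Let $P$ be the Bernoulli law with parameter $p$. Let $\pi$ be the law of the pair $(a,b)$, where $a$ has law $P$, and $b$ is either equal to $a$ or an independent copy of $a$, each with probability $1/2$. Thus
$$
\pi(0,1)=\pi(1,0)=\frac{p(1-p)}2,\qquad \pi(1,1)=\frac{p(1+p)}2 .
$$
We build two configurations $\omega,\omega'$ and a set of \emph{active} vertices. The vertices with $|x|\leq k$ are active. The vertices $y$ with $k<|y|\leq r$ are then visited one by one, each after its parent, using fresh randomness.
\begin{itemize}
\item If $y^-$ is active, we draw $(\omega_y,\omega'_y)$ with law $\pi$. The vertex $y$ is active if and only if $\omega_y\vee\omega'_y=1$.
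\item If $y^-$ is not active, we draw $\omega_y=\omega'_y$ with law $P$, and $y$ is not active.
\end{itemize}
The joint law does not depend on the order of the visits. Given the past, both $\omega_y$ and $\omega'_y$ have law $P$. Hence each of $\omega$ and $\omega'$ has the product law.

\begin{lemma}\label{le:bilinear}
If $|y|=r$ and $F_1,F_2$ are non-negative functions of the configuration, then
$$
\dE\big[F_1(\omega)F_2(\omega')\IND(y\hbox{ is active})\big]\leq\theta^{\,r-k}\big(\dE F_1(\omega)^2\big)^{1/2}\big(\dE F_2(\omega)^2\big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Put $l=r-k$. Let $a,b\in\{0,1\}^l$ be the restrictions of $\omega,\omega'$ to the last $l$ edges of the path from $o$ to $y$. The vertex $y$ is active if and only if $a_j\vee b_j=1$ for all $j$, and each such pair $(a,b)$ has probability $\prod_j\pi(a_j,b_j)$.

By visiting this path first, we see that given $(a,b)$ the remaining coordinates of $\omega$ have the product law, and so do those of $\omega'$. Let $\bar F_1(a)^2$ and $\bar F_2(b)^2$ be the averages of $F_1^2$ and $F_2^2$ over the remaining coordinates. By the conditional Cauchy-Schwarz inequality, the expectation in the lemma is at most
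$$
\sum_{a,b}\bar F_1(a)\bar F_2(b)\prod_{j=1}^l(a_j\vee b_j)\,\pi(a_j,b_j)=\langle u_1,M^{\otimes l}u_2\rangle .
$$
Here $u_1(a)=\bar F_1(a)\sqrt{P^{\otimes l}(a)}$, the vector $u_2$ is defined likewise, and
$$
M=\left(\frac{(a\vee b)\,\pi(a,b)}{\sqrt{P(a)P(b)}}\right)_{a,b\in\{0,1\}}=\frac12\begin{pmatrix}0&\sqrt{p(1-p)}\\ \sqrt{p(1-p)}&1+p\end{pmatrix}.
$$
We have $\|u_1\|^2=\dE F_1^2$ and $\|u_2\|^2=\dE F_2^2$. The norm of $M$ is the positive root of $t(t-(1+p)/2)=p(1-p)/4$. At $t=\theta$, the left-hand side equals $(3+p)(1-p)/16\geq p(1-p)/4$. Therefore $\|M\|\leq\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{th:decay}}

Let $A,A'$ be the adjacency operators of $\omega,\omega'$, and set $\psi=(A-z)^{-1}\phi$ and $\psi'=(A'-z)^{-1}\phi$. Let $U$ be the set of active vertices with $|x|<r$, and let $\Pi=1-\IND_U$ be the coordinate projection onto its complement. Since $\Pi\phi=\phi$,
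$$
\langle\phi,\psi'\rangle-\langle\psi,\phi\rangle=\langle(A-z)\psi,\Pi\psi'\rangle-\langle\psi,\Pi(A'-z)\psi'\rangle=J+2i\eta\langle\psi,\Pi\psi'\rangle,
$$
where $J=\langle\psi,(A\Pi-\Pi A')\psi'\rangle$. By \eqref{eq:ward}, the imaginary part of the left-hand side is $\eta(\|\psi\|^2+\|\psi'\|^2)$. We obtain the identity
\begin{equation}\label{eq:identity}
\eta\big(\|\IND_U\psi\|^2+\|\IND_U\psi'\|^2+\|\Pi(\psi-\psi')\|^2\big)=\Im J .
\end{equation}

An edge with no endpoint in $U$ has the same state in $\omega$ and $\omega'$. Hence $\Pi A\Pi=\Pi A'\Pi$, and
$$
A\Pi-\Pi A'=\IND_UA\Pi-\Pi A'\IND_U .
$$
An edge between $U$ and its complement is of the form $y^-y$ with $y^-\in U$. If $y$ is not active, this edge is closed in both configurations. If $y$ is active, then $|y|=r$. Consequently,
$$
|J|\leq\sum_{|y|=r}\IND(y\hbox{ is active})\big(|\psi(y^-)||\psi'(y)|+|\psi(y)||\psi'(y^-)|\big).
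$$
Now $\psi$ is a function of $\omega$, and $\psi'$ is the same function of $\omega'$. Set $\sigma(x)=(\dE|\psi(x)|^2)^{1/2}$, so that $\sum_x\sigma(x)^2\leq\eta^{-2}$. Lemma \ref{le:bilinear} and the Cauchy-Schwarz inequality give
$$
\dE|J|\leq2\theta^{\,r-k}\sum_{|y|=r}\sigma(y^-)\sigma(y)\leq2\sqrt d\,\theta^{\,r-k}\eta^{-2}.
$$
The expectation of the left-hand side of \eqref{eq:identity} is at least $2\eta\sum_{|x|\leq k}\sigma(x)^2$, and the theorem follows. \qed

\section{Comparison with the universal cover}\label{sec:cover}

In this section we prove Theorem \ref{th:cover}. We first show that the laws of the resolvent entries of $G$ nearly satisfy the recursion which holds on a tree. We then show that this recursion is stable, with a loss polynomial in $1/\eta$. The graph $G$ has girth at least $2h+2$, the point $z$ is fixed with $\eta\leq1$, and
$$
\beta=\theta^{h/4}.
$$
We identify $\dC$ with $\dR^2$ and write $\xi\cdot w$ for the Euclidean scalar product.

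\subsection{Approximate independence of the branches}

Fix a vertex $v$. Let $G^v$ be the graph obtained by deleting the edges at $v$, and let $A^v$ and $R^v$ be the adjacency operator and the resolvent of $\perc(G^v,p)$. For a neighbor $x$ of $v$ in $G$, we set $Y_x=R^v_{xx}$.

\begin{lemma}\label{le:indep}
For distinct neighbors $x,y$ of $v$, we have $\dE|R^v_{xy}|\leq C\beta\eta^{-3/2}$. Moreover, for any set $I$ of neighbors of $v$ and any $\xi\in\dR^2$,
$$
\Big|\dE\prod_{x\in I}e^{i\xi\cdot Y_x}-\prod_{x\in I}\dE e^{i\xi\cdot Y_x}\Big|\leq C|\xi|\,\beta\,\eta^{-5/2}.
$$
\end{lemma}

\begin{proof}
Fix $x$ and put $k=\lfloor h/2\rfloor$, so that $\theta^{h-k}\leq\theta^k\leq2\beta^2$. Let $S$ be the vertex set of $(G^v,x)_k$, and let $\cF$ be the $\sigma$-algebra generated by the edges outside $(G^v,x)_k$. The ball $(G^v,x)_h$ is a tree, and any other neighbor $y$ of $v$ is at distance at least $2h$ from $x$ in $G^v$. By Theorem \ref{th:decay},
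\begin{equation}\label{eq:far}
\dE\|\IND_SR^ve_y\|\leq C\beta\eta^{-3/2}.
\end{equation}
This gives the first claim.

Next, $Y_y$ is nearly $\cF$-measurable. Let $\tilde A$, $\tilde R$ and $\tilde Y_y$ be obtained from $A^v$, $R^v$ and $Y_y$ by closing all edges of $(G^v,x)_k$. We have $\tilde R-R^v=\tilde R(A^v-\tilde A)\IND_SR^v$, so \eqref{eq:far} yields
\begin{equation}\label{eq:meas}
\dE|Y_y-\tilde Y_y|\leq C\beta\eta^{-5/2}.
\end{equation}

We now show that $Y_x$ is nearly independent of $\cF$. Set $F=\dE[e^{i\xi\cdot Y_x}\,|\,\cF]$. Let $f=ab$ be an edge of $G^v$ outside $(G^v,x)_k$, and put
$$
s_f=\dE\big[|R^v_{xa}|^2+|R^v_{xb}|^2\,\big|\,\cF\big].
$$
Both $a$ and $b$ are at distance at least $k$ from $x$. Theorem \ref{th:decay}, applied with radii $0$ and $k$, shows that $s_f\leq C\beta^2\eta^{-3}$ for every state of the outside edges. Also, $\sum_fs_f\leq d\eta^{-2}$.

Let the superscripts $0$ and $1$ indicate that $\omega_f$ is set to that value. By the resolvent identity,
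$$
Y_x^1-Y_x^0=-R^{v,1}_{xa}R^{v,0}_{bx}-R^{v,1}_{xb}R^{v,0}_{ax},
$$
whence $|F^1-F^0|\leq|\xi|(s_f^1+s_f^0)/2$. Since $p(1-p)$ is smaller than both $p$ and $1-p$, the Efron-Stein inequality \cite{BLM} gives
\begin{equation}\label{eq:var}
\Var(F)\leq p(1-p)\sum_f\dE|F^1-F^0|^2\leq\frac{|\xi|^2}2\,\dE\sum_fs_f^2\leq C|\xi|^2\beta^2\eta^{-5}.
\end{equation}

Finally, assume that $x\in I$. Let $Z=\prod_{y\in I\setminus\{x\}}e^{i\xi\cdot Y_y}$, and let $\tilde Z$ be the same product with $\tilde Y_y$ in place of $Y_y$. As $\tilde Z$ is $\cF$-measurable and has modulus one,
$$
\big|\dE[e^{i\xi\cdot Y_x}Z]-\dE e^{i\xi\cdot Y_x}\,\dE Z\big|\leq2\,\dE|Z-\tilde Z|+\Var(F)^{1/2}\leq C|\xi|\beta\eta^{-5/2},
$$
by \eqref{eq:meas} and \eqref{eq:var}. We conclude by induction on $|I|\leq d$.
\end{proof}

The passage to the Wasserstein distance is a standard smoothing argument.

\begin{lemma}\label{le:fourier}
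Let $X,X'$ be complex random variables bounded by $b$. If $|\dE e^{i\xi\cdot X}-\dE e^{i\xi\cdot X'}|\leq\alpha|\xi|$ for all $\xi\in\dR^2$, then $W(X,X')\leq C\sqrt{\alpha b}$.
\end{lemma}

\begin{proof}
Let $\varphi$ be $1$-Lipschitz with $\varphi(0)=0$. Truncating $\varphi(w)$ at $\pm(2b-|w|)_+$ does not change it on the disc of radius $b$. We may thus assume that $\varphi$ vanishes outside the disc of radius $2b$, and then $\|\nabla\varphi\|_{L^2}\leq Cb$. Let $\varphi_t$ be its convolution with the centered Gaussian law of covariance $t^2\,\mathrm{Id}$. We have $\|\varphi-\varphi_t\|_\infty\leq2t$. By Fourier inversion, the Cauchy-Schwarz inequality and Plancherel's theorem,
$$
|\dE\varphi_t(X)-\dE\varphi_t(X')|\leq C\alpha\int|\xi||\hat\varphi(\xi)|e^{-t^2|\xi|^2/2}d\xi\leq C\alpha b/t .
$$
Take $t=\sqrt{\alpha b}$.
\end{proof}

\subsection{An approximate distributional recursion}

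For an oriented edge $(u,v)$ of $G$, let $X_{uv}$ be the diagonal entry at $v$ of the resolvent after the edge $uv$ has been closed. We attach a law $\nu_x$ to each vertex $x$ of the universal cover $T$. At the root, $\nu_o$ is the law of $R^G_{oo}$. If $x$ is a path whose last step is $(u,v)$, then $\nu_x$ is the law of $X_{uv}$. Let $\nu^*_x$ be the law of
\begin{equation}\label{eq:rec}
-\Big(z+\sum_{y\ \mathrm{child\ of}\ x}\omega_yX_y\Big)^{-1},
\end{equation}
where all variables are independent, $X_y$ has law $\nu_y$ and $\omega_y$ is Bernoulli with parameter $p$. All these laws are supported on $\{w:\Im w\geq0,\ |w|\leq1/\eta\}$.

\begin{lemma}\label{le:onestep}
For every vertex $x$ of $T$, we have $W(\nu_x,\nu_x^*)\leq\Delta$, where $\Delta=C\beta^{1/2}\eta^{-5}$.
\end{lemma}

\begin{proof}
Let $v$ be the endpoint of the path $x$. The children of $x$ correspond to a set $N$ of neighbors of $v$: all of them if $x=o$, and all but the previous vertex of the path otherwise. By Schur's complement formula, $\nu_x$ is the law of
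$$
-\Big(z+\sum_{a,b\in I}R^v_{ab}\Big)^{-1},\qquad I=\{a\in N:\omega_{va}=1\}.
$$
The set $I$ is independent of $R^v$, and the sum has non-negative imaginary part. The map $w\mapsto-(z+w)^{-1}$ is $\eta^{-2}$-Lipschitz on the closed upper half-plane. It is therefore enough to prove that, for each fixed $I$, the sum is within Wasserstein distance $C\beta^{1/2}\eta^{-3}$ of a sum of independent copies of the $X_{va}$, $a\in I$.

By Lemma \ref{le:indep}, removing the terms with $a\neq b$ costs at most $C\beta\eta^{-3/2}$. By Lemmas \ref{le:indep} and \ref{le:fourier}, replacing the variables $Y_a=R^v_{aa}$ by independent copies costs at most $C\beta^{1/2}\eta^{-7/4}$. Finally, $R^ve_a$ vanishes at $v$, so the resolvent identity gives
$$
|X_{va}-Y_a|\leq\eta^{-1}\sum_{b\sim v,\ b\neq a}|R^v_{ab}|.
$$
Hence $W(X_{va},Y_a)\leq C\beta\eta^{-5/2}$, and the lemma follows.
\end{proof}

\subsection{Stability and proof of Theorem \ref{th:cover}}

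Let $l\geq1$. Place numbers $X_x$ with $\Im X_x\geq0$ at the vertices of depth $l$ of $T$, and apply \eqref{eq:rec} up to the root. By Schur's formula, the value at the root is $Q_{oo}$, where
$$
Q=(A_l-z-D)^{-1}.
$$
Here $A_l$ is the adjacency matrix of $\perc((T,o)_{l-1},p)$. The matrix $D$ is diagonal, with $D_{yy}=\sum_{x\ \mathrm{child\ of}\ y}\omega_xX_x$ if $y$ has depth $|y|=l-1$, and $D_{yy}=0$ otherwise. Since $\Im(z+D)\geq\eta$, we have $\|Q\|\leq1/\eta$.

Let $a=\eta/(4d)$. Conjugation by the diagonal matrix $(e^{a|y|})$ changes $A_l$ by at most $d(e^a-1)\leq\eta/2$ in norm, and leaves $z+D$ unchanged. This gives the Combes-Thomas bound
\begin{equation}\label{eq:CT}
\sum_{|y|=l-1}|Q_{oy}|^2\leq4\eta^{-2}e^{-2a(l-1)}.
\end{equation}

Let $\rho_l$ be the law of $Q_{oo}$ when the $X_x$ are independent with laws $\nu_x$, and independent of the percolation. We put $\rho_0=\nu_o$. Then $\rho_1=\nu_o^*$, so $W(\rho_0,\rho_1)\leq\Delta$. For $l\geq1$, the law $\rho_{l+1}$ is obtained by using the laws $\nu^*_x$ in place of $\nu_x$ at depth $l$.

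Take independent pairs $(X_x,X_x^*)$, $|x|=l$, with marginals $\nu_x,\nu^*_x$ and $\dE|X_x^*-X_x|\leq\Delta$. Let $Q^t$ be the matrix associated with $X^t_x=(1-t)X_x+tX^*_x$, for $0\leq t\leq1$. Then
\begin{equation}\label{eq:deriv}
\frac d{dt}Q^t_{oo}=\sum_{|y|=l-1}\ \sum_{x\ \mathrm{child\ of}\ y}\omega_x(X_x^*-X_x)(Q^t_{oy})^2 .
\end{equation}
The factors in each term are dependent, but we can separate them at a polynomial cost. Let $\hat Q$ be the matrix $Q^t$ with the single value $X^t_x$ replaced by $0$. It is independent of $(X_x,X^*_x)$, and
$$
Q^t_{oy}=\hat Q_{oy}(1+\omega_xX^t_xQ^t_{yy}),\qquad\hat Q_{oy}=Q^t_{oy}(1-\omega_xX^t_x\hat Q_{yy}).
$$
Both parentheses are bounded by $2\eta^{-2}$. Hence
$$
\dE\big[|X^*_x-X_x||Q^t_{oy}|^2\big]\leq4\eta^{-4}\Delta\,\dE|\hat Q_{oy}|^2\leq16\eta^{-8}\Delta\,\dE|Q^t_{oy}|^2 .
$$
By \eqref{eq:CT} and \eqref{eq:deriv}, $W(\rho_l,\rho_{l+1})\leq C\eta^{-10}\Delta e^{-2a(l-1)}$. Summing, we get for all $l$,
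$$
W(\nu_o,\rho_l)\leq C\eta^{-11}\Delta\leq C\eta^{-16}\theta^{h/8}.
$$

The variable $R^T_{oo}$ is also of the form $Q_{oo}$, where $X_x$ is the resolvent at the root of the percolated subtree of descendants of $x$. The same interpolation and \eqref{eq:CT} show that $W(\rho_l,R^T_{oo})\leq C\eta^{-3}e^{-2a(l-1)}$. We let $l\to\infty$ and use $\theta^{h/8}\leq e^{-(1-p)h/32}$. \qed

\section{Rates of convergence in finite graphs}\label{sec:rate}

In this section, $G$ has $n$ vertices and $\delta$ is given by \eqref{eq:delta}. All spectral measures are supported on $[-d,d]$, so we may assume that $\delta<1$. Then $G$ contains a copy of $(\dT_d,o)_h$. Hence $n\geq2^h$ and
\begin{equation}\label{eq:ndelta}
\delta\geq e^{-h}\geq n^{-3/2}.
\end{equation}
Changing the state of one edge modifies $A$ by an operator of trace norm $2$. The resolvents $R,R'$ before and after the change therefore satisfy
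\begin{equation}\label{eq:flip}
\sum_x|R_{xx}-R'_{xx}|\leq2\eta^{-2}.
\end{equation}

\subsection{Removing the short cycles}

We write $\gamma_o(z)=R^{\dT_d}_{oo}(z)$, so that $\dE\gamma_o=g_\mu$.

\begin{proposition}\label{prop:average}
For every $1$-Lipschitz function $\varphi:\dC\to\dR$ and every $z$ with $0<\eta\leq1$,
$$
\Big|\frac1n\sum_x\dE\varphi(R_{xx}(z))-\dE\varphi(\gamma_o(z))\Big|\leq C\eta^{-16}\delta^{1/32}.
$$
\end{proposition}

\begin{proof}
Delete all edges at the vertices counted by $B(h)$. This destroys every cycle of length at most $2h+1$. Then join each vertex of degree less than $d$ to the roots of new infinite $(d-1)$-ary trees, until its degree is $d$. The resulting graph $\hat G$ is $d$-regular and has girth at least $2h+2$. Theorem \ref{th:cover} applies at each of its vertices, with $T=\dT_d$.

The graph $\hat G$ differs by at most $3dB(h)$ edges from the disjoint union of $G$ and the new trees. Couple the percolations on the common edges. By \eqref{eq:flip}, the sum of $|R^G_{xx}-R^{\hat G}_{xx}|$ over the vertices of $G$ is at most $6dB(h)\eta^{-2}$. The proposition follows.
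\end{proof}

\subsection{Proof of Theorem \ref{th:rate}}

Let $H=\perc(G,p)$. By \eqref{eq:flip} and the Efron-Stein inequality, the variance of $g_{\mu_H}(z)=n^{-1}\sum_xR_{xx}$ is at most $2d/(n\eta^4)$. With Proposition \ref{prop:average} and \eqref{eq:ndelta}, this gives, for $\eta\leq1$,
\begin{equation}\label{eq:L1}
\dE|g_{\mu_H}(z)-g_\mu(z)|\leq C\eta^{-16}\delta^{1/32}.
\end{equation}
To compute $W(\mu_H,\mu)$, it is enough to use $1$-Lipschitz functions $\varphi$ on $\dR$ which are bounded by $d$ and supported on $[-2d,2d]$. The convolution of such a function with the Cauchy density $\eta/(\pi(t^2+\eta^2))$ is uniformly within $C\eta\log(e/\eta)$ of $\varphi$. Its integral against a measure $\nu$ is $\pi^{-1}\int\varphi(\lambda)\Im g_\nu(\lambda+i\eta)d\lambda$. Hence
$$
W(\mu_H,\mu)\leq C\eta\log(e/\eta)+d\int_{-2d}^{2d}|g_{\mu_H}(\lambda+i\eta)-g_\mu(\lambda+i\eta)|\,d\lambda .
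$$
Taking $\eta=\delta^{1/544}$ and using \eqref{eq:L1}, we find that $\dE W(\mu_H,\mu)\leq C\delta^{1/600}$.

By Lidskii's inequality, changing one edge moves $\mu_H$ by at most $2/n$ in the distance $W$. There are at most $dn/2$ edges. By the bounded differences inequality \cite{BLM}, $W(\mu_H,\mu)$ exceeds its mean by $t$ with probability at most $\exp(-nt^2/d)$. We take $t=\delta^{1/600}$, for which $nt^2\geq\sqrt n$ by \eqref{eq:ndelta}. \qed

\subsection{Proof of Corollary \ref{cor:rate}}

We have $W(\mu_H,\mu)\leq Cs^2$. Statement (i) holds because $t\mapsto(t-z)^{-1}$ is $\eta^{-2}$-Lipschitz. For (ii), bound the indicator function of $[a,b]$ above and below by $1/s$-Lipschitz functions.

For (iii), we use an integrality argument of the type introduced by L\"uck \cite{Luck}, see also \cite{ATV}. Let $\lambda_1,\ldots,\lambda_N$ be the eigenvalues of a finite graph, and let $\nu$ be their empirical measure. The product of the $\lambda_j-\lambda_k$ over all ordered pairs with $\lambda_j\neq\lambda_k$ is a non-zero algebraic integer which is invariant under Galois conjugation. Its modulus is thus at least $1$. Each factor has modulus at most $2d$, so
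$$
\nu\otimes\nu\big(\{(t,t'):0<|t-t'|<s\}\big)\leq\frac{\log(2d)}{\log(1/s)} .
$$
The set is open, so this bound passes to weak limits. By Theorem \ref{th:rate} applied to regular graphs of growing girth, $\mu$ is a limit of empirical measures of finite graphs. Taking disjoint unions, so is $\nu=(\mu_H+\mu)/2$.

Fix $t\in\dR$. It follows that one of the intervals $(t-s/2,t]$ and $(t,t+s/2)$, say $I_0$, satisfies $\nu(I_0)\leq C/\sqrt{\log(1/s)}$. Let $F(t)=(\mu_H-\mu)((-\infty,t])$. Then $|F(t)-F(t')|\leq2\nu(I_0)$ for $t'\in I_0$, and $\int|F|=W(\mu_H,\mu)$. Averaging over $t'\in I_0$ gives $|F(t)|\leq2\nu(I_0)+Cs$. This proves (iii). \qed

\section{The resolvent of the tree on its absolutely continuous spectrum}\label{sec:tree}

The integral over $\lambda$ of $(\Im\gamma_o(\lambda+i\eta))^2$ is always at most $\pi/\eta$, and point spectrum makes it of that order. To bound eigenvectors in the supremum norm, we need to save a power of $\eta$ on the absolutely continuous spectrum.

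\begin{proposition}\label{prop:tree}
Assume that $p(d-1)>1$ and let $\veps>0$. There exist a Borel set $K\subset[-d,d]$ and constants $\kappa\in(0,1)$ and $\eta_0,C_0>0$, depending only on $d,p,\veps$, such that
\begin{equation}\label{eq:massK}
\frac1\pi\int_K\dE\,\Im\gamma_o(\lambda+i0)\,d\lambda\geq m(p)-\veps
\end{equation}
and, for all $0<\eta\leq\eta_0$,
\begin{equation}\label{eq:second}
\int_K\dE\big(\Im\gamma_o(\lambda+i\eta)\big)^2d\lambda\leq C_0\,\eta^{\kappa-1}.
\end{equation}
\end{proposition}

The idea is that a wave whose energy is not too close to an eigenvalue of a finite tree must spread over many branches, and one of these branches carries it to infinity.

\subsection{Forks and blocks}

Let $\cT$ be the cluster of $o$ in $\perc(\dT_d,p)$. For $x\in\cT$, let $\cT_x$ be the subtree formed by $x$ and its descendants, and let $\gamma_x(z)$ be the diagonal entry at $x$ of its resolvent. We have
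\begin{equation}\label{eq:schur}
-1/\gamma_x=z+\sum_{y\ \mathrm{child\ of}\ x}\gamma_y ,
\end{equation}
where, in this section, children are taken in $\cT$.

A \emph{fork} is a vertex $w\neq o$ with at least two children whose subtrees are infinite. If $v$ is a fork or the root, its \emph{successors} are the forks $w\in\cT_v\setminus\{v\}$ such that there is no fork strictly between $v$ and $w$. The \emph{block} $F_v$ is what remains of $\cT_v$ after removing the trees $\cT_w$ of all its successors. If $\cT$ is finite, then $F_o=\cT$.

We use the classical decomposition of a supercritical Galton-Watson tree \cite[Section I.12]{AN}. If vertices are marked according to whether their subtree is finite or infinite, we obtain a two-type branching process. The finite subtrees are subcritical Galton-Watson trees with bounded offspring, so their sizes have an exponential moment. A vertex $x\neq o$ with infinite subtree is a fork with a fixed positive probability. This has three consequences.
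\begin{itemize}
\item Almost surely, each child of $v$ with infinite subtree leads to exactly one successor. A fork thus has between $2$ and $d-1$ successors. The root has at most $d$, and at least one if $\cT$ is infinite.
\item Given $F_v$ and the positions of the successors $w$ of $v$, the trees $\cT_w$ are independent with a common law $\dP_*$. This is the law of a Galton-Watson tree with offspring distribution $\mathrm{Bin}(d-1,p)$, conditioned on its root having at least two children with infinite subtrees.
\item A block consists of $v$, at most $d$ paths of geometric lengths, and at most $d$ finite subtrees attached to each of these vertices. Hence there are $a,M>0$ such that $e^{a|F_v|}$ has mean at most $M$, both for $v=o$ and under $\dP_*$.
\end{itemize}

A \emph{chain} of length $j$ is a sequence $o=v_0,v_1,\ldots,v_j$ in which each vertex is a successor of the previous one. The sum of $\exp(a(|F_{v_0}|+\cdots+|F_{v_j}|))$ over these chains has mean at most $d^jM^{j+1}$. By Markov's inequality, there is $\Lambda=\Lambda(d,p)$ such that, for all $k\geq1$, the event
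$$
\cE_k=\big\{|F_{v_0}|+\cdots+|F_{v_j}|\leq\Lambda k\hbox{ for every chain of length }j\leq2k+2\big\}
$$
satisfies
\begin{equation}\label{eq:geom}
\dP(\cE_k^c)\leq e^{-k}.
\end{equation}
It will be important that this event does not depend on the energy.

\subsection{The set of energies}

For $L\geq1$, let $K_L$ be the set of $\lambda\in[-d,d]$ such that:
\begin{enumerate}[(a)]
\item for every finite tree $F$, the distance from $\lambda$ to the spectrum of $F$ is at least $L^{-|F|}$;
\item for every $0<\eta\leq1/L$, we have $\dP_*\big(\Im(-1/\gamma(\lambda+i\eta))<1/L\big)\leq1/(2d^2)$, where $\gamma$ is the resolvent at the root.
\end{enumerate}
These sets increase with $L$. They are closed, since the probability in (b) is lower semicontinuous in $\lambda$.

\begin{lemma}\label{le:KL}
If $L$ is large enough, then \eqref{eq:massK} holds with $K=K_L$.
\end{lemma}

\begin{proof}
We have $m(p)=\pi^{-1}\int\dE\,\Im\gamma_o(\lambda+i0)d\lambda$. By monotone convergence, it suffices to show that almost every $\lambda$ with $\dE\,\Im\gamma_o(\lambda+i0)>0$ belongs to some $K_L$.

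There are at most $4^j$ unlabeled trees with $j$ vertices. The set where (a) fails therefore has Lebesgue measure at most $\sum_j2j(4/L)^j$, which tends to $0$. The eigenvalues of finite trees are excluded in a similar way in \cite{B}.

For (b), we use a well-known zero-one law, see for instance \cite[Lemma 3.1]{BCS}. For almost every $\lambda$, all boundary values $\gamma_x(\lambda+i0)$ almost surely exist and are finite. By \eqref{eq:schur}, they are non-zero and satisfy $\Im\gamma_x=|\gamma_x|^2\sum_y\Im\gamma_y$. Let $u$ be the probability that $\Im\gamma(\lambda+i0)=0$ for the unconditioned Galton-Watson tree. Then $u=(1-p+pu)^{d-1}$, so $u$ is either $1$ or the extinction probability. In the first case, $\Im\gamma_o(\lambda+i0)=0$ almost surely. In the second case, since finite trees have real boundary values, $\Im\gamma(\lambda+i0)>0$ almost surely on survival. Then $\Im(-1/\gamma(\lambda+i\eta))$ has $\dP_*$-almost surely a positive limit as $\eta\downarrow0$, and (b) holds for $L$ large.
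\end{proof}

We fix such an $L$, and take $K=K_L$ and $\eta_0=1/L$.

\subsection{Propagation of a wave along the tree}

Let $z=\lambda+i\eta$ with $\lambda\in K$ and $0<\eta\leq\eta_0$. Set $\psi=Re_o/\gamma_o$, where $R$ is the resolvent of $\cT$. Then $\psi(o)=1$, and $(A-z)\psi$ vanishes outside $o$. For $x\neq o$ with parent $x^-$, the restriction of $\psi$ to $\cT_x$ is $-\psi(x^-)(A_{\cT_x}-z)^{-1}e_x$. Together with \eqref{eq:ward}, this gives
\begin{equation}\label{eq:flux}
\psi(x)=-\gamma_x\psi(x^-),\qquad\eta\sum_{y\in\cT_x}|\psi(y)|^2=|\psi(x)|^2\,\Im(-1/\gamma_x).
\end{equation}
The second identity also holds for $x=o$. Hence, for every $x\in\cT$,
\begin{equation}\label{eq:leak}
1/|\gamma_o|\geq\Im(-1/\gamma_o)\geq|\psi(x)|^2\,\Im(-1/\gamma_x).
\end{equation}

\begin{lemma}\label{le:UC}
Let $w$ be a successor of $v$, and let $b$ be the maximum of $|\psi|$ over $w$ and the successors of $w$. Then
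$$
|\psi(v)|\leq(3dL)^{|F_v|+|F_w|}\,b .
$$
\end{lemma}

\begin{proof}
Let $y$ be a child of $w$. If $y$ is not a successor of $w$, it belongs to a connected component $F$ of $F_w\setminus\{w\}$. This is a finite tree, whose outside neighbors are $w$ and at most one successor of $w$. The restriction of $\psi$ to $F$ thus satisfies $\|(A_F-z)\psi|_F\|\leq2b$. By (a), we get $|\psi(y)|\leq2L^{|F_w|}b$. This bound is also true if $y$ is a successor.

Let $w=x_0,x_1,\ldots,x_l=v$ be the path from $w$ to $v$. Since $|z|\leq d+1$, the equation at $w$ gives
$$
|\psi(x_1)|\leq\big(d+1+2(d-1)L^{|F_w|}\big)b\leq3dL^{|F_w|}b .
$$
For $1\leq j<l$, the children $y\neq x_{j-1}$ of $x_j$ have finite subtrees, of total size $n_j$ say. By (a) and \eqref{eq:flux}, they satisfy $|\psi(y)|\leq L^{n_j}|\psi(x_j)|$. The equation at $x_j$ then gives
$$
|\psi(x_{j+1})|\leq3dL^{n_j}\max\big(|\psi(x_j)|,|\psi(x_{j-1})|\big).
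$$
Since $l+n_1+\cdots+n_{l-1}\leq|F_v|$, the lemma follows.
\end{proof}

\begin{lemma}\label{le:tail}
There exists $C_1=C_1(d,p,L)>0$ such that, for all $k\geq1$ and all $z$ as above,
$$
\dP\big(\cE_k\cap\{|\gamma_o(z)|>e^{C_1k}\}\big)\leq2^{-2^k}.
$$
\end{lemma}

\begin{proof}
Call a fork $w$ \emph{$0$-good} if $\Im(-1/\gamma_w)\geq1/L$. Call a fork, or the root, \emph{$(j+1)$-good} if it has a successor $w$ such that $w$ and all successors of $w$ are $j$-good. Whether a fork is $j$-good depends only on its subtree. Let $q_j$ be the $\dP_*$-probability that it is not.

A fork has at least two successors, with independent subtrees. By the union bound, each of them fails the above requirement with probability at most $dq_j$. Hence $q_{j+1}\leq(dq_j)^2$. By (b), $d^2q_0\leq1/2$, so $d^2q_j\leq2^{-2^j}$ for all $j$. The probability that $\cT$ is infinite and the root is not $(k+1)$-good is therefore at most $dq_k\leq2^{-2^k}$.

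Assume that $\cE_k$ holds. If $\cT$ is finite, then $|\gamma_o|\leq L^{\Lambda k}$ by (a). Suppose now that the root is $(k+1)$-good. From a $(j+1)$-good vertex $v$, we choose a successor $w$ as in the definition, and move to a vertex where $|\psi|$ is maximal among $w$ and its successors. This vertex is $j$-good. After $k+1$ moves from the root, we reach a $0$-good fork $x$ along a chain of length at most $2k+2$. We apply Lemma \ref{le:UC} to each move. Only blocks of this chain appear, and each appears at most twice. Thus
$$
1=|\psi(o)|\leq(3dL)^{2\Lambda k}|\psi(x)| .
$$
By \eqref{eq:leak}, $|\gamma_o|\leq L(3dL)^{4\Lambda k}$. This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tree}}

It remains to check \eqref{eq:second}. For every realization of the tree, $\Im\gamma_o\leq1/\eta$ and $\int_\dR\Im\gamma_o(\lambda+i\eta)d\lambda=\pi$. We split the integral in \eqref{eq:second} according to three cases: $|\gamma_o|\leq e^{C_1k}$; the event of Lemma \ref{le:tail} holds; $\cE_k$ fails. Using \eqref{eq:geom}, we get
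$$
\int_K\dE\big(\Im\gamma_o(\lambda+i\eta)\big)^2d\lambda\leq\pi e^{C_1k}+2d\,\eta^{-2}\,2^{-2^k}+\pi\eta^{-1}e^{-k}.
$$
Let $\kappa=1/(1+C_1)$ and $k=1+\lfloor\kappa\log(1/\eta)\rfloor$. The first and third terms are $O(\eta^{\kappa-1})$. The second is bounded, because $2^k\geq\eta^{-\kappa\log2}$. \qed

\section{Delocalization in percolation graphs}\label{sec:deloc}

We now prove Theorem \ref{th:deloc}. If $p(d-1)\leq1$, all clusters of the tree are finite and $m(p)=0$. We thus assume that $p(d-1)>1$, and take $K$, $\kappa$, $\eta_0$ and $C_0$ from Proposition \ref{prop:tree}. We set
$$
\eta=\delta^{1/1800},
$$
and assume that $\delta$ is small enough in terms of $d,p,\veps$.

\medskip\noindent{\em Step one: two estimates on the resolvent.}
Let $H=\perc(G,p)$. On the event of Theorem \ref{th:rate}, Corollary \ref{cor:rate}(i) gives $|g_{\mu_H}-g_\mu|\leq C\eta$ on the line $\Im z=\eta$. By \eqref{eq:massK} and Fatou's lemma, it follows that, for $\delta$ small,
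\begin{equation}\label{eq:first}
\frac1\pi\int_K\Im g_{\mu_H}(\lambda+i\eta)\,d\lambda\geq m(p)-2\veps .
\end{equation}
Next, consider
$$
S=\frac1n\sum_x\int_K\big(\Im R_{xx}(\lambda+i\eta)\big)^2d\lambda .
$$
The function $w\mapsto\min((\Im w)^2,\eta^{-2})$ is $2/\eta$-Lipschitz. By Proposition \ref{prop:average} and \eqref{eq:second},
$$
\dE S\leq C_0\eta^{\kappa-1}+C\eta^{-17}\delta^{1/32}\leq C_0\eta^{\kappa-1}+1 .
$$
By \eqref{eq:flip}, changing one edge modifies $S$ by at most $8d/(n\eta^3)$. The bounded differences inequality shows that $\dP(S\geq\dE S+1)\leq\exp(-n\eta^6/(16d^3))$, and $n\eta^6\geq\sqrt n$ by \eqref{eq:ndelta}. Hence, with probability at least $1-2\exp(-\sqrt n/(16d^3))$, we have both \eqref{eq:first} and
\begin{equation}\label{eq:S}
S\leq(C_0+2)\,\eta^{\kappa-1}.
\end{equation}

\medskip\noindent{\em Step two: counting eigenvectors.}
Assume that \eqref{eq:first} and \eqref{eq:S} hold. Let $(\psi_j)$ be any orthonormal basis of eigenvectors, with eigenvalues $(\lambda_j)$. Define
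$$
P_j(\lambda)=\frac{\eta}{(\lambda-\lambda_j)^2+\eta^2},\qquad w_j=\frac1\pi\int_KP_j(\lambda)\,d\lambda\in[0,1].
$$
The left-hand side of \eqref{eq:first} is $n^{-1}\sum_jw_j$. The set $N=\{j:w_j\geq\veps\}$ therefore has at least $(m(p)-3\veps)n$ elements.

Let $j\in N$. The integral of $P_j/\pi$ over $\{|\lambda-\lambda_j|>2\eta/\veps\}$ is at most $\veps/2$. Its integral over the rest of $K$, a set of measure at most $4\eta/\veps$, is thus at least $\veps/2$. By the Cauchy-Schwarz inequality,
$$
\int_KP_j(\lambda)^2d\lambda\geq\Big(\frac{\pi\veps}2\Big)^2\frac{\veps}{4\eta}\geq\frac{\veps^3}{2\eta}.
$$
Since $\Im R_{xx}(\lambda+i\eta)=\sum_j|\psi_j(x)|^2P_j(\lambda)$ is a sum of non-negative terms, we deduce that
$$
S\geq\frac1n\sum_j\|\psi_j\|_4^4\int_KP_j(\lambda)^2d\lambda\geq\frac{\veps^3}{2\eta n}\sum_{j\in N}\|\psi_j\|_4^4 .
$$
By \eqref{eq:S}, the number of $j\in N$ with $\|\psi_j\|_4^4>\eta^{\kappa/2}$ is at most $2(C_0+2)\veps^{-3}\eta^{\kappa/2}n$. For $\delta$ small, this is at most $\veps n$. Hence at least $(m(p)-4\veps)n$ eigenvectors satisfy
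$$
\|\psi_j\|_\infty\leq\|\psi_j\|_4\leq\eta^{\kappa/8}=\delta^{\kappa/14400}.
$$
Replacing $\veps$ by $\veps/4$ and taking $c$ small enough, we obtain Theorem \ref{th:deloc}. \qed

\end{document}
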